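\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{\par\medskip\noindent{\bf Proof of #1: }}{\hfill$\Box$\par\medskip}
\newcommand{\eps}{\varepsilon}

\title{The Last Logarithm: Near-Optimal Streaming Algorithms\\ for Matching Size in Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-pass estimation of the maximum matching size of an $n$-vertex graph of arboricity $c$ whose edges are inserted in adversarial order. The best known algorithm with polylogarithmic space has approximation factor $(c+2)(1+\eps)$ and uses $O(\eps^{-2}\log^2 n)$ bits. We improve both the space and the factor.
\begin{itemize}
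\item {\em (Space)} The factor $(c+2)(1+\eps)$ can be achieved, with constant error probability, in $O(\eps^{-3}\log n\,(\log\log n)^2)$ bits. Every constant-factor approximation needs $\Omega(\log n)$ bits.
\item {\em (Approximation Factor)} For each fixed $c$, a factor strictly below $2$ can be achieved in $O(\log n\,(\log\log n)^2)$ bits. The factor is $2-(\pi^2/8+o(1))/c^2$, and the constant $\pi^2/8$ cannot be improved with $o(\sqrt n)$ bits.
\end{itemize}
The saving in space comes from a test that certifies the presence of many ``good'' edges, with polynomially small probability of a false alarm, while holding only $O(\log\log n)$ edges.
\end{abstract}

\section{Introduction}

The size $M^*$ of a maximum matching is one of the basic statistics of a graph, and a standard test case for models of computation on large inputs. In the streaming model the edges are read once, in an order that the algorithm does not control. A matching may have $n/2$ edges, so an algorithm with little memory can only hope to estimate its size.

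Much of the progress on this problem concerns sparse graphs. A graph has \emph{arboricity} at most $c$ if it is a union of $c$ forests; for planar graphs one can take $c=3$. Esfandiari et al.~\cite{EHLMO} gave an $O(c)$-approximation in $\tilde O(cn^{2/3})$ space. They also showed that a factor below $3/2$ needs $\Omega(\sqrt n)$ bits, even on forests. Cormode, Jowhari, Monemizadeh and Muthukrishnan~\cite{CJMM} reached polylogarithmic space by counting \emph{good} edges, those followed by only a few adjacent edges in the stream. For fixed $\eps$ they obtained the factor $(22.5c+6)(1+\eps)$ with $O(c\log^2 n)$ words. McGregor and Vorotnikova~\cite{MV} sharpened this to the factor $(c+2)(1+\eps)$ with $O(\eps^{-2}\log n)$ words, that is, $O(\eps^{-2}\log^2 n)$ bits. To our knowledge this is still the best published result; see the recent account in~\cite{McG26}.

\subsection{Our Contributions}

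Our first result replaces the remaining $\log n$ words by $(\log\log n)^2$ words. Throughout, $\eps,\delta\in(0,1/2)$, and a word has $O(\log n)$ bits.

\begin{theorem}\label{thm:space}
Given an insertion-only stream, in adversarial order, of a graph with arboricity at most $c$, a randomized one-pass algorithm can output a $(c+2)(1+\eps)$-approximation of $M^*$ with probability at least $1-\delta$ using $O(\eps^{-3}(\log\log n)^2\log\frac1\delta)$ words.
\end{theorem}

The same dependence on $n$ is enough for a factor below $2$.

\begin{theorem}\label{thm:ratio}
There are constants $\rho_c$ with
\[
\rho_1=\frac74,\qquad \rho_c\le 1+\cos\frac{\pi}{4c+2}<2,\qquad \rho_c=2-\frac{\pi^2}{8c^2}+O(c^{-9/4}),
\]
such that, in the setting of Theorem~\ref{thm:space}, a $(\rho_c+\eps)$-approximation can be computed with probability at least $1-\delta$ using $2^{O(c\eps^{-2}\log(c/\eps))}(\log\log n)^2\log\frac1\delta$ words.
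\end{theorem}

For planar graphs the factor drops from $5+\eps$ to $1.975$. Both the space and the factor are close to the best possible.

\begin{theorem}\label{thm:lower}
Fix $c$ and $\rho$. A one-pass algorithm that outputs a $\rho$-approximation of $M^*$ with probability at least $2/3$ on graphs of arboricity at most $c$ needs
\begin{enumerate}
\item[(a)] $\Omega(\log n)$ bits, whatever the value of $\rho$;
\item[(b)] $\Omega(\sqrt n)$ bits if $\rho<1+\cos\frac{\pi}{2c+2}=2-\frac{\pi^2}{8c^2}+O(c^{-3})$.
\end{enumerate}
\end{theorem}

We do not know whether the factor $(\log\log n)^2$ can be removed, and our bounds on the approximation factor meet only asymptotically in $c$. The saving in space concerns moderate $\delta$: the algorithm of~\cite{MV} succeeds with high probability, and Theorem~\ref{thm:space} does not improve on it when $\delta=1/n$.

To see where the last logarithm comes from, recall that good edges must be sampled at a rate that depends on the unknown answer. One can try all rates in parallel~\cite{CJMM}, or lower the rate whenever the sample overflows~\cite{MV}. The second method needs a large sample even for constant $\delta$. The set of good edges can be renewed polynomially many times, as happens when many stars are fed in rotation, and a small sample will sooner or later overflow by chance.

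We look for a different kind of evidence that the rate is too high: a tree of $\Theta(\log n)$ distinct sampled edges, each of which was good when its parent arrived. Such a tree is very unlikely to exist if there are always few good edges. Its members need not be in memory together, and we build it by $O(\log\log n)$ doublings that hold two edges each. This locates the right rate within a factor $2^{O((\log\log n)^2)}$, and we run only the rates in that window. Steering a window of rates by a rough estimate is familiar from counting distinct elements~\cite{KNW}; what is new here is the rough estimator.

For Theorem~\ref{thm:ratio} we give weights to the good edges. They are assigned by an online water-filling rule that reads the stream \emph{backwards}, so the weight of an edge depends only on later edges. We show that a bounded part of this future suffices on average. Table~\ref{tab} compares the bounds.

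\begin{table}[t]
\centering
\begin{tabular}{|l||l|l|}
\hline
Reference & Approximation factor & Space in bits\\
\hline
\cite{EHLMO} & $5c+9+\eps$ & $\tilde O(n^{2/3})$\\
\cite{CJMM} & $22.5c+6+\eps$ & $O(\log^3 n)$\\
\cite{MV} & $c+2+\eps$ & $O(\log^2 n)$\\
Theorem~\ref{thm:space} & $c+2+\eps$ & $O(\log n\,(\log\log n)^2)$\\
Theorem~\ref{thm:ratio} & $2-(\pi^2/8+o(1))/c^2$ & $O(\log n\,(\log\log n)^2)$\\
\hline
\cite{EHLMO} & below $3/2$ & $\Omega(\sqrt n)$\\
Theorem~\ref{thm:lower}(a) & any constant & $\Omega(\log n)$\\
Theorem~\ref{thm:lower}(b) & below $1+\cos(\pi/(2c+2))$ & $\Omega(\sqrt n)$\\
\hline
\end{tabular}
\caption{One-pass bounds for insertion-only streams of arboricity $c$. The space column treats $c$, $\eps$ and the error probability as constants.}
\label{tab}
\end{table}

\subsection{Further Related Streaming Work}

When deletions are allowed, McGregor~\cite{McG26} achieves the factor $(c+2)(1+\eps)$ in $\tilde O(n^{2/3})$ space for fixed $c$ and $\eps$. For planar graphs under vertex arrivals, Jowhari~\cite{Jow} obtains $3.5+\eps$ in $\tilde O(\sqrt n)$ space. Bury and Schwiegelshohn~\cite{BS} show that a factor $1+O(\eps)$ needs $\Omega(n^{1-\eps})$ bits. For \emph{finding} a matching of a general graph in one pass and $\tilde O(n)$ space, Assadi, Jiang and Xiang~\cite{AJX} prove that the greedy factor $2$ is optimal.

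Our weights come from the primal-dual approach to online matching under edge arrivals. In that model the competitive ratio $1/2$ is optimal on general graphs~\cite{GKMSW}. It can be beaten on forests and on graphs of bounded degree~\cite{BST}. Bosek, Gutowski, Putra and Zych-Pawlewicz~\cite{BGPZ} recently proved that the optimal ratio on forests is $4/7$. The case $c=1$ of Lemmas~\ref{lem:water} and~\ref{lem:ladders} gives their ratio again, by a rule that can be simulated in a stream.

\section{Preliminaries and Notations}

The stream $e_1,\dots,e_m$ lists the edges of a simple graph $G=(V,E)$ with $V=[n]$. It is fixed before the algorithm tosses any coins, and $n$ and $c$ are known. Fresh random bits are free, but stored ones count as space. A $\rho$-approximation is a number in $[M^*,\rho M^*]$. Logarithms are binary. We assume that $m\ge1$ and that $n$ exceeds a suitable absolute constant.

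If $G$ has arboricity at most $c$, then every vertex set $S$ spans at most $c|S|$ edges, and $G$ has an orientation with out-degrees at most $c$. We use three known results.
\begin{itemize}
\item \emph{Vizing's theorem.} A simple graph of maximum degree $\Delta$ is a union of $\Delta+1$ matchings.
\item \emph{Edmonds' theorem}~\cite{Edm}. Suppose nonnegative edge weights sum to at most $1$ at each vertex, and to at most $(|S|-1)/2$ inside each set $S$ of odd size. Then their total is at most $M^*$. In bipartite graphs the first condition suffices.
\item \emph{Boolean Hidden Matching}~\cite{GKKRW,VY}. Let $4\mid r$. Alice has $x\in\{0,1\}^r$. Bob has an involution $\pi$ of $[r]$ without fixed points and the bits $w_i=x_i\oplus x_{\pi(i)}\oplus z$, for an unknown bit $z$. For Bob to find $z$ with probability $2/3$ from one message, Alice must send $\Omega(\sqrt r)$ bits, even with public coins.
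\end{itemize}

\section{Algorithms for Bounded Arboricity Graphs}

Fix an integer $\Delta>c$. The following notion is that of~\cite{CJMM}, with $\alpha=\Delta-1$.

\begin{definition}
The edge $e_i$ is \emph{good at time $t\ge i$} if each of its endpoints lies in fewer than $\Delta$ of the edges $e_{i+1},\dots,e_t$. Let $E_t$ be the set of edges that are good at time $t$, and let $P_t=\max_{s\le t}|E_s|$.
\end{definition}

Each $E_t$ has maximum degree at most $\Delta$. An edge that stops being good never becomes good again. If an edge is stored on arrival, two counters tell us whether it is still good.

\subsection{Characterization lemmas}

Parts (a) and (b) of the next lemma follow the counting argument of~\cite{MV}, and they are all that Theorem~\ref{thm:space} needs from this subsection. Part (c) is a form of Solomon's matching sparsifier~\cite{Sol}.

\begin{lemma}\label{lem:good}
If $G$ has arboricity at most $c$, then
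\begin{enumerate}
\item[(a)] $M^*\le|E_m|\le(\Delta+1)M^*$;
\item[(b)] $P_m\le\frac{\Delta}{\Delta-c}|E_m|$;
\item[(c)] for $\Delta\ge4c$, the set $E_m$ contains a matching of size at least $(1-4c/\Delta)M^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the set of vertices of degree at least $\Delta$ in $G$, and let $m_L$ be the number of edges that avoid $H$. All these edges are in $E_m$. Let each vertex of $H$ put a tag on its last $\Delta$ edges. An edge with one endpoint in $H$ is in $E_m$ if it has a tag, and an edge inside $H$ is in $E_m$ if it has two. At most $c|H|$ edges lie inside $H$, so
\[
|E_m|\ge m_L+(\Delta-c)|H|.
\]
Since $M^*\le m_L+|H|$ and $|E_t|\le m_L+\Delta|H|$, we get (b) and the first inequality of (a). The second is Vizing's theorem.

For (c), let $M_L$ consist of the edges of a maximum matching that avoid $H$, so $M^*\le|M_L|+|H|$. Let $M_H$ be a maximal matching among the edges of $E_m$ between $H$ and $V\setminus(H\cup V(M_L))$. Let $H'$ be the part of $H$ that it misses. By maximality, all edges tagged by $H'$ lie inside $S=H\cup V(M_L)\cup V(M_H)$. Hence $\Delta|H'|\le2c|S|\le4c(|M_L|+|H|)$. The matching $M_L\cup M_H\subseteq E_m$ has size $|M_L|+|H|-|H'|$, which proves (c).
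\end{proof}

We now define the weights. A \emph{ladder} consists of numbers $0<p_1<\dots<p_{d+1}\le1$ and $w_1,\dots,w_d>0$ with
\[
p_k+p_{d+1-k}=1,\qquad w_k=w_{d+1-k}\qquad(1\le k\le d).
\]
It determines a convex piecewise linear function $f$ with $f(0)=0$, whose $k$-th piece has slope $p_{k+1}$ and rises by $w_k$. Put $W=\sum_kw_k$ and $\lambda_k=w_k(1-p_k/p_{k+1})$. Given a parameter $0<b<W/2$, let $\Lambda=f^{-1}(W-b)$. For $a,a'\in[0,\Lambda]$, let $\xi(a,a')$ be the largest $x\ge0$ such that
\begin{equation}\label{eq:feas}
a+x\le\Lambda,\qquad a'+x\le\Lambda,\qquad f(a+x)+f(a'+x)\le W,
\end{equation}
and let it be $0$ if there is no such $x$. \emph{Water-filling} processes the edges of a graph one by one. The \emph{load} of a vertex is the total weight given to its edges so far, and an edge whose endpoints have loads $a,a'$ receives the weight $\xi(a,a')$.

\begin{lemma}\label{lem:water}
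Let $\rho>0$ and $C=\rho(W-2b)$, and suppose that
\begin{enumerate}
\item[(i)] $c\lambda_k\le b$ for each piece $k$ on which $f$ takes a value in $[b,W-b]$;
\item[(ii)] $\Lambda\le C$;
\item[(iii)] $2f^{-1}(W/2)\le9C/8$, or $c=1$.
\end{enumerate}
Then on every graph of arboricity at most $c$, and for every edge order, the total weight $Y$ produced by water-filling satisfies $M^*/\rho\le Y/C\le M^*$.
\end{lemma}

\begin{proof}
We start with the lower bound. Suppose an edge receives weight $x$, after which its endpoints have loads $a,a'$. Define its \emph{excess} as
\[
[f(a)-f(a-x)]+[f(a')-f(a'-x)]-x.
\]
All slopes are at most $1$, so the excess is at most each of the two brackets.

We claim that it is also at most $b/c$. Assume $x>0$ and let $t=\max\{b,f(a)\}$. By~\eqref{eq:feas} we have $t\in[b,W-b]$ and $f(a')\le W-t$. Write $t=w_1+\dots+w_{k-1}+\phi w_k$ with $\phi\in[0,1]$, and let $k'=d+1-k$. By symmetry, $W-t=w_1+\dots+w_{k'-1}+(1-\phi)w_{k'}$. The pieces before the $k$-th have slope at most $p_k$, so
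\[
f(a)-f(a-x)-p_kx\le(p_{k+1}-p_k)\frac{\phi w_k}{p_{k+1}}=\phi\lambda_k.
\]
Likewise $f(a')-f(a'-x)-p_{k'}x\le(1-\phi)\lambda_{k'}$. Adding these, and using $p_k+p_{k'}=1$ and (i), proves the claim.

Orient the graph with out-degrees at most $c$. Let $L_v$ be the final load of $v$, and let $y_v$ be $f(L_v)$ minus the excesses of the edges leaving $v$. Then $\sum_vy_v=Y$, and the two bounds on the excess give $y_v\ge0$ and $y_v\ge f(L_v)-b$. For every edge $uv$, either $f(L_u)+f(L_v)\ge W$ or one endpoint has load $\Lambda$. In both cases $y_u+y_v\ge W-2b$. Summing over a maximum matching gives $Y\ge(W-2b)M^*$.

For the upper bound we apply Edmonds' theorem to the weights divided by $C$. The vertex conditions hold by (ii), which settles the case $c=1$. Otherwise put $\sigma=C/8$, and suppose an odd set $S$ spans weight more than $C(|S|-1)/2$. From now on count only the edges of positive weight inside $S$, and call $C$ minus the load of a vertex its \emph{slack}. The final slacks in $S$ are nonnegative and sum to less than $8\sigma$. By~\eqref{eq:feas}, convexity and (iii), just after an edge is processed its two loads sum to at most $9\sigma$. Equivalently, its two slacks sum to at least $7\sigma$.

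Let $uv$ be the last edge. The nonempty set $Z=S\setminus\{u,v\}$ then has final slack less than $\sigma$ in total. Undo the edges in reverse order, stopping when the next one lies inside $Z$ or none is left. When we first reach an edge $uz$ with $z\in Z$, the load of $u$ is at most $\sigma$ plus the current slack of $Z$. This bounds the weight of all edges between $u$ and $Z$. The same holds for $v$. So whichever of $u,v$ is reached first returns less than $2\sigma$ of slack to $Z$, and the other returns less than $\sigma+3\sigma$. When we stop, the slack of $Z$ is less than $7\sigma$. But it is at least $7\sigma$ if the next edge lies inside $Z$, and at least $8\sigma$ if no edge is left. This contradiction proves the odd-set conditions.
\end{proof}

\begin{lemma}\label{lem:ladders}
For each $c$, conditions (i)--(iii) can be met with $\rho=\rho_c$, where the constants $\rho_c$ are as in Theorem~\ref{thm:ratio}.
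\end{lemma}

\begin{proof}
For $c=1$ take $p=(\frac13,\frac12,\frac23,1)$, $w=(3,4,3)$ and $b=1$. Then every $\lambda_k$ is $1$, $W-2b=8$ and $\Lambda=14$, so $\rho=7/4$ works.

For $c\ge2$ we will choose an integer $g$ and put $\theta=\pi/(2g)$, $s_k=\sin k\theta$, $\tau=\sin^2\theta$, and
\[
d=2g-2,\qquad p_k=\frac{s_k}{s_k+s_{k+1}},\qquad w_k=s_ks_{k+1},\qquad\rho=1+\cos\theta.
\]
The symmetries of a ladder follow from $s_{2g-k}=s_k$. The identity $s_{k+1}^2-s_ks_{k+2}=\tau$ gives $1/p_k-1/p_{k+1}=\tau/w_k$. So the $p_k$ increase, and $\lambda_k=p_k\tau$. The $k$-th piece has length $w_k/p_{k+1}=w_k+s_{k+1}^2-\tau$. Using $\sum_{k=1}^{2g-1}s_k^2=g$ and $\sum_{k=1}^gs_k^2=(g+1)/2$, we find
\[
W=g\cos\theta,\qquad f^{-1}(W)=\rho W-(g-1)\tau,\qquad 2f^{-1}(W/2)=\rho W+1-g\tau.
\]
Let $B=f^{-1}(W)-\Lambda$, so that $B\ge b$. As $\rho\le2$, conditions (ii) and (iii) follow from
\begin{equation}\label{eq:two}
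(g-1)\tau+B\ge4b\qquad\text{and}\qquad1-g\tau+4b\le C/8.
\end{equation}

First take $g=2c+1\ge5$ and $b=2c\tau/3$. Condition (i) holds because $p_d=2\cos\theta/(1+2\cos\theta)\le2/3$. Since $(g-1)\tau=3b$, the first inequality of~\eqref{eq:two} holds. From $\tau\le\pi^2/(4g^2)$ we get $b<0.14$ and $4b-g\tau=(g-4)\tau/3\le\pi^2/192<0.06$. Also $C>1.95\,(5\cdot0.95-0.28)>8.7$, so the second inequality holds. This gives $\rho=1+\cos(\pi/(4c+2))$.

For large $c$ take instead
\[
i=\lfloor c^{1/4}\rfloor,\qquad\bar p=\frac{i+1}{2i+1},\qquad b=c\bar p\tau,\qquad g=c+1+\Big\lceil\frac{2c}{2i+1}\Big\rceil+(i+1)^3.
\]
Since $s_k/k$ decreases, $p_i\ge1-\bar p$, and so $p_k\le\bar p$ for $k\le d+1-i$. The last $i$ pieces rise by at most $\tau\sum_{k\le i}k(k+1)\le\tau(i+1)^3/3<b$ in total. Thus (i) concerns only pieces $k\le d-i$, for which it holds. These pieces have slope at most $\bar p$, so
\[
B\ge\big(b-\tau(i+1)^3/3\big)/\bar p\ge\big(c-(i+1)^3\big)\tau.
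\]
As $4b=(2c+2c/(2i+1))\tau$, the first inequality of~\eqref{eq:two} follows. In the second, the left side tends to $1$ and the right side to infinity. Finally $g=c+O(c^{3/4})$, so $\rho=2-\pi^2/(8c^2)+O(c^{-9/4})$.
\end{proof}

The weight of an edge may depend on an arbitrarily long chain of other edges. The next lemma cuts these chains, using alternating upper and lower bounds as in correlation decay arguments.

\begin{lemma}\label{lem:local}
Let $Y$ be the total weight when water-filling processes $E_m$ in reverse order of arrival, and let $C\ge\Lambda$. For every integer $r\ge1$ there are values $z_e\in[0,1]$ with
\[
\Big|\sum_{e\in E_m}z_e-Y/C\Big|\le2|E_m|/r,
\]
such that a procedure started at the arrival of $e$ computes $z_e$ in $O((2\Delta)^{2r})$ words.
\end{lemma}

\begin{proof}
The function $\xi$ is symmetric and nonincreasing in each argument. If $x$ satisfies~\eqref{eq:feas} for $(a,a')$ and $0<\gamma\le x$, then $x-\gamma$ satisfies it for $(a+\gamma,a')$. Hence $a+\xi(a,a')$ is nondecreasing in $a$, and $\xi$ is $1$-Lipschitz in each argument.

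For $u\in e\in E_m$, let $L(u,e)$ be the load of $u$ just before $e$ is processed. Define $L^0=0$ and
\[
L^k(u,e)=\sum_{e'=uv\in E_m\text{ arriving after }e}\xi\big(L^k(u,e'),L^{k-1}(v,e')\big).
\]
That is, $u$ runs through its edges from last to first, updating its load by $a\mapsto a+\xi(a,L^{k-1}(v,e'))$. All values stay in $[0,\Lambda]$. The final loads of these runs sum to
\[
T_k=\sum_{e=uv\in E_m}\Big[\xi\big(L^k(u,e),L^{k-1}(v,e)\big)+\xi\big(L^k(v,e),L^{k-1}(u,e)\big)\Big].
\]
By the monotonicity above, $L^k$ and $T_k$ are nonincreasing functions of the vector $L^{k-1}$. At the vector $L$ these functions take the values $L$ and $2Y$. Starting from $L^0=0$, induction gives
\[
L^0\le L^2\le\dots\le L\le\dots\le L^3\le L^1,\qquad T_2\le T_4\le\dots\le2Y\le\dots\le T_3\le T_1.
\]
For odd $k$, symmetry and the Lipschitz bound give
\[
T_k-T_{k+1}\le\sum_{e\in E_m}\sum_{v\in e}\big(L^{k+1}(v,e)-L^{k-1}(v,e)\big).
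\]
The right sides telescope over $k=1,3,\dots,2r-1$, so $0\le r(T_{2r-1}-2Y)\le2\Lambda|E_m|$. Let $z_e$ be the term of $e$ in $T_{2r-1}$, divided by $2C$ and rounded to a multiple of $1/r$. This gives the stated error.

A \emph{record of depth $k$} for $e$ holds $e$ and its two counters. If $k\ge1$, it also holds records of depth $k-1$ for the next $\Delta-1$ edges at each endpoint. It can be built online in $O((2\Delta)^k)$ words. At the end it shows whether $e\in E_m$. If so, it contains all later edges adjacent to $e$, and by induction it determines $L^i(u,e)$ for $u\in e$ and $i\le k$. So a record of depth $2r-1$ determines $z_e$.
\end{proof}

\subsection{A rough estimate in $O(\log\log n)$ space}

We next follow $P_t$ up to a factor $2^{O((\log\log n)^2)}$. Let
\[
h=\lceil2\log n\rceil,\qquad D=\lceil\log(3h)\rceil,\qquad Q=h^{6D+1}.
\]
We identify each edge with its position in $\{1,\dots,2^h\}$. A \emph{block} is a dyadic interval of positions. The blocks form a binary tree of height $h$, and any two are nested or disjoint.

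Let $X$ be a set of edges whose membership is revealed on arrival. A \emph{slot} is initially empty and holds at most one edge. At time $t$ it first drops its edge if that edge is not in $E_t$. Then, if $e_t\in X$, the slot \emph{accepts} and stores $e_t$ if it is empty, and \emph{rejects} $e_t$ otherwise. The \emph{slot of a block} is a slot started at the first position of the block. Algorithm~\ref{alg:filter} uses slots to select, online, a subset $F(X)\subseteq X$.

\begin{algorithm}[ht]
{\bf Initialization:} Mark each block of length at least $2$ independently with probability $h^{-4}$. A marked block is \emph{active} if no larger block containing it is marked.

\medskip
{\bf Stream Processing:} During an active block $I$, run the slot of $I$ and the slot of the right half of $I$. Put an edge of the right half in $F(X)$ if the first slot rejects it and the second accepts it.
\caption{The filter $F$}\label{alg:filter}
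\end{algorithm}

Active blocks are disjoint, and the marks need not be stored. Whenever no active block is running, we toss the coins of the blocks that begin at the current position, largest first. A filter started in mid-stream first tosses the coins of all blocks containing its starting position. So a filter takes $O(1)$ words.

\begin{lemma}\label{lem:filter}
Fix $X$ and $t$, and let $Z=X\cap E_t$. If $|Z|\ge h^7$, then $|F(X)\cap E_t|\ge|Z|/h^6$ with probability at least $1-3h^{-3}$.
\end{lemma}

\begin{proof}
Exactly $|Z|-1$ blocks meet $Z$ in both halves. Some $r\ge|Z|/(2h)$ of them have the same length, and so are disjoint. Let $J$ be one of these. Edges of $Z$ stay good until time $t$, so the slot of $J$ accepts at most one of them. Hence it rejects some $z\in Z\cap J$.

Let $I$ be the smallest block with $z\in I\subseteq J$ whose slot rejects $z$. It is not a singleton, and the slot of the half containing $z$ accepts $z$. This is the right half, since the left half starts where $I$ does. Thus $z\in F(X)$ whenever $I$ is active.

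We obtain $r$ disjoint blocks $I$, chosen without reference to the marks. Each has a marked proper ancestor with probability at most $h^{-3}$. By Markov's inequality, with probability at least $1-2h^{-3}$ at least $r/2$ of them have none. None of the $r$ blocks is an ancestor of another. So, given the marks of all their proper ancestors, those without a marked ancestor are active independently with probability $h^{-4}$. The expected number of active ones is at least $|Z|/(4h^5)\ge h^2/4$. By a Chernoff bound at least $|Z|/(8h^5)\ge|Z|/h^6$ are active, except with probability $e^{-h^2/32}\le h^{-3}$.
\end{proof}

For an integer $k\ge1$, the procedure $\mathrm{Test}(k)$ puts each edge that arrives from its starting time onwards into $X_0$, independently with probability $1/(2k)$. It computes $X_i=F_i(X_{i-1})$ for $i=1,\dots,D$ with independent filters $F_i$. It \emph{fires} when an edge enters $X_D$. It uses $O(D)$ words.

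\begin{lemma}\label{lem:test}
Let $\mathrm{Test}(k)$ start at a fixed time $s$.
\begin{enumerate}
\item[(a)] The probability that it fires at some time $t$ with $P_t\le k$ is at most $2^{-2h}$.
\item[(b)] Fix $t$. If $E_t$ contains at least $4kQ$ of the edges $e_s,\dots,e_t$, then the test fires by time $t$ with probability at least $1-(3D+1)h^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal T_0$ be a single node. Form the rooted tree $\mathcal T_i$ from two copies of $\mathcal T_{i-1}$ by making one root a child of the other. An \emph{$i$-certificate} labels the $2^i$ nodes of $\mathcal T_i$ with distinct edges of the stream, so that the label of each child is good when the label of its parent arrives.

We claim that every $x\in X_i$ is the root of an $i$-certificate with labels in $X_0$, and that for $i\ge1$ all its labels lie in the active block of $F_i$ containing $x$. This is trivial for $i=0$. Let $i\ge1$ and let $I$ be that block. The slot of $I$ rejected $x$. So it held an earlier edge $y\in X_{i-1}\cap I$ that was good when $x$ arrived. If $i=1$, the pair $x,y$ is the certificate.

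If $i\ge2$, let $I_x$ and $I_y$ be the active blocks of $F_{i-1}$ containing $x$ and $y$. If they were equal, the slot of their right half would have accepted $x$ while still holding $y$. So they are different, and hence disjoint. Each meets $I$, and neither contains $I$, because $I$ contains both $x$ and $y$. Thus both lie inside $I$. The $(i-1)$-certificates of $x$ and $y$ therefore have disjoint labels, all in $I$. Making $y$ a child of $x$ proves the claim.

Now count the $D$-certificates whose root arrives at a time $t$ with $P_t\le k$. There are at most $2^h$ choices for the root. All other labels arrive earlier, so each has at most $k$ choices once its parent is chosen. A given certificate lies in $X_0$ with probability at most $(2k)^{-2^D}$. The probability in (a) is therefore at most $2^h2^{-2^D}\le2^{-2h}$.

For (b), a Chernoff bound gives $|X_0\cap E_t|\ge Q$ except with probability $h^{-3}$. The marks of $F_i$ are independent of $X_{i-1}$, and $Q/h^{6(D-1)}=h^7$. So Lemma~\ref{lem:filter} applies $D$ times, and it leaves $X_D\cap E_t$ nonempty.
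\end{proof}

The \emph{tracker} keeps an integer $j$, initially $0$, and runs $\mathrm{Test}(2^j)$. When the test fires, it increments $j$ and starts a fresh test with the next edge. It stops testing if $j$ reaches $h$. Let $j_t$ be the value of $j$ after $e_t$ is processed.

\begin{lemma}\label{lem:tracker}
With probability $1-o(1)$, we have $2^{j_t-1}\le P_t\le8Q\,2^{j_t}$ for all $1\le t\le m$.
\end{lemma}

\begin{proof}
Call the period spent at value $j$ \emph{phase $j$}. For $j<h$, condition on its starting time $s$. Apply Lemma~\ref{lem:test} with $k=2^j$, using part (b) at the first time $t$, if any, when $E_t$ contains $4kQ$ of the edges $e_s,\dots,e_t$. The total failure probability over all phases is $O(D/h^2)=o(1)$. Suppose there is no failure.

If $j_t\ge1$, then $\mathrm{Test}(2^{j_t-1})$ has fired by time $t$, so $P_t>2^{j_t-1}$. If $j_t=0$, we use $P_t\ge1$.

During phase $j$, at most $4Q2^j$ of its edges are good at any one time. For $j<h$ this is because their number grows by at most one per step and the phase ends by the time it reaches $4Q2^j$. For $j=h$ it is trivial. After the phase their number cannot grow. Summing over the phases gives $|E_t|\le8Q2^{j_t}$. As $j_t$ is nondecreasing, the same bound holds for $P_t$.
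\end{proof}

\subsection{The $O((\log\log n)^2)$ space algorithm for insert-only streams}

Suppose each $e\in E_m$ has a value $z_e\in[0,1]$ that is computed by a deterministic procedure started at the arrival of $e$. Suppose this procedure uses at most $\omega\ge1$ words, whether or not $e$ stays good. Algorithm~\ref{alg:main} estimates the sum of these values.

\begin{algorithm}[ht]
{\bf Initialization:} Let $R=\lceil10^5\eta^{-2}\rceil$, $K=\lceil24\kappa R\rceil$ and $U=\lceil\log(Qh^2)\rceil$. Start the tracker. An integer level $\ell$ is \emph{open} while $|\ell-j|\le U$. It has the rate $q_\ell=\min\{1,R/2^\ell\}$ and a sample $S_\ell$, which is empty when the level opens and is discarded when it closes.

\medskip
{\bf Stream Processing:} For each edge $e_t$:
\begin{enumerate}
\item At each open level $\ell$, feed $e_t$ to the procedures of the stored edges, and delete the edges that are no longer good. Select $e_t$ with probability $q_\ell$. If it is selected and $|S_\ell|<K$, add it to $S_\ell$ and start its procedure.
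\item Feed $e_t$ to the tracker and update the set of open levels.
\end{enumerate}

{\bf Post Processing:} Find the largest open $\ell$ with $|S_\ell|/q_\ell\ge2^\ell$ and return $\sum_{e\in S_\ell}z_e/q_\ell$. If there is no such level, return $0$.
\caption{Estimating $\sum_{e\in E_m}z_e$, with parameters $\kappa$ and $\eta$}\label{alg:main}
\end{algorithm}

\begin{lemma}\label{lem:main}
Let $1\le\kappa\le h$ and $1/h\le\eta\le1/2$, and suppose $P_m\le\kappa|E_m|$. Algorithm~\ref{alg:main} uses $O(\omega\kappa\eta^{-2}(\log\log n)^2)$ words. With probability at least $0.9$, its output is within $\eta|E_m|$ of $\sum_{e\in E_m}z_e$.
\end{lemma}

\begin{proof}
There are $2U+1=O((\log\log n)^2)$ open levels, each with at most $K$ edges. This gives the space bound.

Condition on a run of the tracker that satisfies Lemma~\ref{lem:tracker}. The selection coins are independent of it. Let $N=|E_m|\ge1$, and define $\ell^*$ by $2^{\ell^*+1}\le N<2^{\ell^*+2}$. Call the levels $\ell^*,\dots,\ell^*+6$ \emph{central}; they satisfy $N/4<2^\ell\le32N$. Since $2^{j_m-1}/\kappa\le N\le8Q2^{j_m}$, they are all open at the end. Fix a central level $\ell$. There are three sources of error.

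First, the level may open late, after some time $t$ with $j_t=\ell-U$. The edges of $E_m$ that it misses all lie in $E_t$. Their number is at most $8Q2^{\ell-U}\le256N/h^2\le\eta N/2$. Let $E'$ be the rest of $E_m$.

Second, a selected edge $e_t\in E'$ may find the sample full. Then at least $K$ other edges of $E_t$ were selected. The expected number of these is at most $q_\ell\kappa N\le4\kappa R\le K/6$. By a Chernoff bound this has probability at most $2^{-K}$, independently of the coin of $e_t$. So all selected edges of $E'$ are stored, except with probability $q_\ell N2^{-K}\le4R2^{-K}$.

Third, there is the sampling error. The sum of $z_e/q_\ell$ over the selected edges of $E'$ has mean $\sum_{e\in E'}z_e$. Its variance is at most $N2^\ell/R\le32N^2/R$. By Chebyshev's inequality it deviates by more than $\eta N/2$ with probability at most $128/10^5$. The same holds with every $z_e$ replaced by $1$.

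So with probability at least $0.98$, every central level estimates both $\sum_{e\in E_m}z_e$ and $N$ within $\eta N$. In that case level $\ell^*$ passes the final check, since $(1-\eta)N\ge2^{\ell^*}$. By Markov's inequality, any level $\ell$ passes it with probability at most $N/2^\ell$. These bounds sum to at most $1/16$ over $\ell\ge\ell^*+7$. The algorithm therefore returns an accurate estimate with probability at least $0.98-1/16-o(1)\ge0.9$.
\end{proof}

In both proofs below, the median of $O(\log\frac1\delta)$ independent runs reduces the error probability to $\delta$, and $\eps$ is rescaled by a constant factor at the end.

\begin{proofof}{Theorem~\ref{thm:space}}
If $1+1/\eps>h$, the $O(\eps^{-2}\log n)$ words of~\cite{MV} are already $O(\eps^{-3})$. Otherwise take $\Delta=c+1+\lfloor\eps c\rfloor$. Lemma~\ref{lem:good} gives
\[
M^*\le|E_m|\le(1+\eps)(c+2)M^*\qquad\text{and}\qquad P_m\le(1+1/\eps)|E_m|.
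\]
Apply Lemma~\ref{lem:main} with $z_e=1$, $\kappa=1+1/\eps$ and $\eta=\eps$, and divide the output by $1-\eps$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:ratio}}
Take $\Delta=\lceil4c/\eps\rceil$ and $r=\lceil(\Delta+1)/\eps\rceil$. If $r>h$, the whole graph fits in the stated space. Otherwise use the ladder of Lemma~\ref{lem:ladders}, and let $Y$ and $z_e$ be as in Lemma~\ref{lem:local}. By Lemma~\ref{lem:good}(c), and Lemma~\ref{lem:water} applied to $(V,E_m)$,
\[
(1-\eps)M^*/\rho_c\le Y/C\le M^*.
\]
By Lemma~\ref{lem:good}(b) we may apply Lemma~\ref{lem:main} with $\kappa=2$, $\eta=1/r$ and $\omega=O((2\Delta)^{2r})$. Its output is within $3|E_m|/r\le3\eps M^*$ of $Y/C$. For small $\eps$, a fixed multiple of the output is therefore a $(\rho_c+O(\eps))$-approximation.
\end{proofof}

\section{Lower Bounds}

\subsection{The $\Omega(\log n)$ bound}

This is a version of the familiar lower bound for testing equality with private coins.

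\begin{proofof}{Theorem~\ref{thm:lower}(a)}
Fix an integer $t>2\rho$ and a prime $q\in[\sqrt n/4,\sqrt n/2]$. Let $g_1,\dots,g_t$ be polynomials over $\mathbb F_q$ of degree less than $\lfloor q/t\rfloor$. In round $i$ of the stream, for each $x\in\mathbb F_q$, join the vertex $(x,g_i(x))\in\mathbb F_q^2$ to a new leaf $v_{i,x}$. The result is a forest of stars. If the polynomials are all equal, then $M^*=q$. If they are all distinct, then $M^*\ge tq-\binom t2q/t>\rho q$.

Consider an algorithm with $S$ bits. Each polynomial determines $t$ stochastic matrices on the $2^S$ memory states, one for each round in which it may be used. Round their entries down to multiples of $1/(10t2^S)$. If $S\le\frac15\log n$, there are at most $(10t2^S+1)^{t4^S}=2^{o(\sqrt n)}$ possible outcomes. There are $q^{\lfloor q/t\rfloor}$ polynomials, so some distinct $g_1,\dots,g_t$ have the same outcome. The final states on $(g_1,\dots,g_t)$ and on $(g_1,\dots,g_1)$ are then within total variation distance $1/10$. The algorithm cannot succeed on both streams with probability $2/3$.
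\end{proofof}

\subsection{The $\Omega(\sqrt n)$ bound}

Boolean Hidden Matching was applied to matching size in~\cite{EHLMO,BS}. We use it once for each step of a hybrid argument over many rounds, in the manner of~\cite{KKS}. As in~\cite{GKMSW,AJX}, the hard instances hide a large matching among many other edges. Here we must also control the arboricity.

A \emph{template} consists of a finite vertex set and \emph{rounds} $(A_1,B_1),\dots,(A_T,B_T)$. The two \emph{sides} $A_t,B_t$ of a round are disjoint and have equal size. We require that each side of a round is contained in or disjoint from each side of every later round. A \emph{realization} chooses a perfect matching between $A_t$ and $B_t$ for each $t$, and streams these matchings in order. The template is \emph{simple} if no two vertices lie on opposite sides in more than one round. It is \emph{$c$-sparse} if each round has a side whose vertices occur in fewer than $c$ later rounds.

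Every realization of a simple $c$-sparse template has arboricity at most $c$. To see this, let the \emph{index} of an edge at an endpoint be the number of later edges there. Assign each edge to an endpoint where its index is smallest, and color it with that index, which is less than $c$. On a cycle of color $i$, each vertex would be assigned exactly one edge of the cycle. Let the latest edge $uv$ of the cycle be assigned to $u$. The edge assigned to $v$ is earlier and has index $i$ at $v$. So $uv$ has index less than $i$ at $v$, a contradiction.

\begin{lemma}\label{lem:template}
If $\rho<1+\cos\frac\pi{2c+2}$, then some simple $c$-sparse template has a realization $G_0$ with a matching of size $\mu_0$ and a realization $G_1$ with a vertex cover of size $\mu_1$, where $\mu_0>\rho\mu_1$.
\end{lemma}

\begin{proof}
Let $\theta=\pi/(2c+2)$. Given $\nu_1$, define $u_0=0$, $u_i=1/\nu_i$ and $\nu_{i+1}=\nu_1-u_i$. For $\nu_1=2\cos\theta$ we get $\nu_i=\sin((i+1)\theta)/\sin(i\theta)$. Then $\nu_1>\dots>\nu_c>1$ and $\nu_{c+1}=u_c=\cos\theta$. Near this point each $\nu_i$ is continuous and increasing in $\nu_1$. So a slightly larger rational $\nu_1$ gives
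\[
\nu_1>\dots>\nu_c>1,\qquad\nu_{c+1}\ge u_c,\qquad1+u_c>\rho.
\]
For $1\le i\le c$ put $\gamma_i=u_i-u_{i-1}=\nu_i-\nu_{i+1}\in(0,1)$.

We construct the rounds from last to first. Vertices are red or white and are kept in disjoint \emph{pools}. A set has \emph{type} $(x,y)$ if it has $x$ red and $y$ white vertices. We allow rational sizes and clear denominators at the end. Each side of a new round will be a pool. Pools may be split but are never merged, so the result is a template.

A set of type $(x,y)$ can \emph{meet} a set of type $(y,x)$. In our construction each of the two sets is a union of pools with a common color ratio. We cut these pools, keeping the ratio, into parts that pair up by size, and each pair forms a new round. In $G_1$ we always match red to white, so the red vertices are a vertex cover. To \emph{retire} $\gamma$ at a meeting means to remove $\gamma$ white vertices from each set, proportionally over the rounds. The retired vertices are matched to each other in $G_0$, and are not used again.

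Start with a stock of type $\nu_i(1,u_i)=(\nu_i,1)$ for each $i=1,\dots,c$. Repeat the following steps.
\begin{enumerate}
\item Create a new set $\Gamma$ of type $(1,\nu_1)$.
\item For $i=1,\dots,c$, let $\Gamma$, now of type $(1,\nu_i)$, meet stock $i$, and retire $\gamma_i$. Then $\Gamma$ has type $(1,\nu_{i+1})$. The stock has type
\[
(\nu_i,1-\gamma_i)=(\nu_i-1)(1,u_i)+(1,u_{i-1}).
\]
Split each of its pools in these proportions, and move the second parts to stock $i-1$.
\item Discard white vertices of $\Gamma$ proportionally until it has type $(1,u_c)$, and move it to stock $c$.
\item Stock $0$ now has type $(1,0)$. Let it meet a new set of type $(0,1)$, and remove both sets.
\end{enumerate}
Each repetition restores the types of the stocks and creates one unit of red vertices. In $G_0$, the retired pairs and the edges of step 4 form a matching, which gains $\sum_i\gamma_i+1=1+u_c$ units per repetition. After enough repetitions, $\mu_0>\rho\mu_1$. The template is $c$-sparse: at its $i$-th meeting in step 2, each vertex of $\Gamma$ occurs in $i-1$ later rounds, and the new set in step 4 occurs in none.

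To make the template simple, take copies of the vertex set indexed by $\mathbb Z_{2T+1}$. Replace round $t$ by the rounds $(A_t\times\{i\},B_t\times\{i+t\})$ for $i\in\mathbb Z_{2T+1}$. The residues $\pm1,\dots,\pm T$ are distinct, so no pair of vertices meets twice. Both realizations carry over, and $\mu_0$ and $\mu_1$ are multiplied by $2T+1$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:lower}(b)}
Take the template of Lemma~\ref{lem:template} and replace each vertex $v$ by a \emph{fiber} $\{v\}\times[N]$. Here $N=\Theta(n)$, and we pad with isolated vertices. The enlarged template is still simple and $c$-sparse, so all its realizations are valid inputs. Suppose an algorithm uses $o(\sqrt N)$ bits along some sequence of $n$. Say that it \emph{accepts} if its output exceeds $(\mu_0+\rho\mu_1)N/2$.

The \emph{table} of a matching in round $t$ is the $A_t\times B_t$ matrix that counts its edges between each two fibers. Given tables $\Phi_1,\dots,\Phi_t$, define a random stream $\mathcal D(\Phi_1,\dots,\Phi_t)$ as follows. The rounds are chosen independently. Round $s\le t$ is uniform among the perfect matchings with table $\Phi_s$, and each later round is a uniform perfect matching. The vertices are then renamed by a uniform permutation, and each round is listed in lexicographic order.

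A \emph{switch of size $r$} subtracts $r$ from two entries $(a,b),(a',b')$ of a table, where $a\ne a'$ and $b\ne b'$, and adds $r$ to the entries $(a,b'),(a',b)$.

\medskip\noindent\emph{Claim.} Suppose the table $\Phi_t'$ arises from $\Phi_t$ by a switch of size $r=\Omega(N)$ with $4\mid r$. Then the acceptance probabilities on $\mathcal D(\Phi_1,\dots,\Phi_{t-1},\Phi_t)$ and $\mathcal D(\Phi_1,\dots,\Phi_{t-1},\Phi_t')$ differ by $o(1)$, uniformly in the tables.

\medskip
To prove this, take an instance of Boolean Hidden Matching of size $r$. Let $\sigma_x$ exchange $(a,i)$ with $(a',i)$, and $(b,i)$ with $(b',i)$, for each $i$ with $x_i=1$. Alice samples the rounds before $t$ and applies $\sigma_x$ to them. For each $i\in[r]$, Bob joins $(a,i)$ and $(a',i)$ to $(b,\pi(i))$ and $(b',\pi(i))$, in this order if $w_i=0$ and crosswise if $w_i=1$. He completes round $t$ by a fixed matching whose table is $\Phi_t$ with $r$ subtracted at $(a,b)$ and $(a',b')$. He samples the later rounds uniformly. The renaming is public, and Alice sends the memory state of the algorithm.

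Because of the renaming, applying $\sigma_x$ to the whole graph does not change the distribution of the stream. Doing so restores Alice's original sample. It gives round $t$ the table $\Phi_t$ if $z=0$ and $\Phi_t'$ if $z=1$. The later rounds remain uniform, since $\sigma_x$ preserves their sides by the definition of a template. We may further apply a uniform permutation inside each fiber. This makes round $t$ uniform given its table and independent of the other rounds, whose distribution is unchanged.

So on every input the stream has exactly one of the two distributions, according to $z$. If the acceptance probabilities differed by a constant, a constant number of repetitions would find $z$ with $o(\sqrt r)$ bits. This proves the claim.

\medskip
Now let $\Phi_1,\dots,\Phi_T$ be the tables of independent uniform matchings. By Chebyshev's inequality, with probability $1-o(1)$ every entry of every $\Phi_t$ is within $N^{2/3}$ of $N/|A_t|$. We ignore the opposite event, at a cost of $o(1)$. Let $r_t$ be the largest multiple of $4$ that is at most $N/|A_t|-N^{2/3}$.

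Fix $G\in\{G_0,G_1\}$. For each pair of edges $ab,a'b'$ in round $t$ of $G$, apply to $\Phi_t$ the switch of size $r_t$ that increases the entries $(a,b)$ and $(a',b')$. Call the result $\Phi_t^G$. Each entry that is not an edge of $G$ is decreased exactly once, so it ends between $0$ and $2N^{2/3}+4$.

Averaging $\mathcal D(\Phi_1^G,\dots,\Phi_{t-1}^G,\Phi_t)$ over $\Phi_t$ gives $\mathcal D(\Phi_1^G,\dots,\Phi_{t-1}^G)$. We can therefore apply the claim to the switches of rounds $1,\dots,T$ in turn, a bounded number of times in all. It follows that the average acceptance probability on $\mathcal D(\Phi_1^G,\dots,\Phi_T^G)$ is within $o(1)$ of that on the stream whose rounds are all uniform. In particular, it is the same for $G_0$ and $G_1$ up to $o(1)$.

However, all but $o(N)$ edges of this stream join fibers that are adjacent in $G$. So $M^*\ge\mu_0N-o(N)$ for $G_0$, and $M^*\le\mu_1N+o(N)$ for $G_1$. The algorithm must accept with probability at least $2/3-o(1)$ in the first case and at most $1/3+o(1)$ in the second. This is a contradiction.
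\end{proofof}

\end{document}
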